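\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb}
\title[A converse to the Casson--Bleiler criterion]{A converse to the Casson--Bleiler criterion and the homological spectrum of a mapping class on finite covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\al}{\alpha}
\newcommand{\eps}{\epsilon}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tW}{\widetilde{W}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}

\keywords{Mapping class groups, Nielsen--Thurston classification, homology of finite covers, Casson--Bleiler criterion, Alexander polynomial}

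\begin{document}
\begin{abstract}
We prove that every pseudo-Anosov mapping class has a power which lifts to a finite cover and acts irreducibly on almost all of its rational homology, with almost all eigenvalues off the unit circle. This gives a necessary and sufficient condition for a mapping class to be pseudo-Anosov in terms of one characteristic polynomial. For an arbitrary mapping class, we show that the upper limit over finite covers of the proportion of eigenvalues off the unit circle equals the fraction of the Euler characteristic carried by the pseudo-Anosov pieces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction, motivation and statement of results}
Let $\Sigma$ be a connected orientable surface of finite type with $\chi(\Sigma)<0$, and let $\Mod(\Sigma)$ be its mapping class group. Every $\psi\in\Mod(\Sigma)$ has finite order, is reducible, or is pseudo-Anosov. Sometimes the action on $H_1(\Sigma,\bQ)$ decides which. On a closed surface, the {\bf Casson--Bleiler criterion} \cite{CB} says that $\psi$ is pseudo-Anosov if its characteristic polynomial is irreducible, is not cyclotomic, and is not a polynomial in $t^k$ for any $k>1$. The converse is false, since a pseudo-Anosov class can act trivially on homology. Koberda and Michalak \cite{KMi} have recently determined which characteristic polynomials force a class to be pseudo-Anosov.

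Koberda \cite{K} showed that finite covers restore the missing information. Every nontrivial mapping class acts nontrivially on the homology of some finite cover, and the actions on all finite covers together determine its Nielsen--Thurston type. His test involves infinitely many covers and is not a condition on eigenvalues. He also showed that the Casson--Bleiler criterion can never hold on the whole homology of a nontrivial regular cover. He then asked whether a class of positive entropy must have an eigenvalue off the unit circle on some cover, a question going back to McMullen, and whether being pseudo-Anosov is homologically visible on a single cover.

The first question was answered positively by Liu \cite{Liu}, and independently by Hadari \cite{H2} for surfaces with boundary, after earlier work of Hadari \cite{H1}. These theorems produce an eigenvalue off the unit circle, but do not say how much of the homology such eigenvalues occupy. On the second question, Koberda and Mangahas \cite{KMa} gave an algorithm which finds the type of $\psi$ from the homology of a cover whose degree is computable from the word length of $\psi$.

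We give an asymptotically optimal answer to the first question, and answer the second by a criterion of Casson--Bleiler type. We need two definitions. A {\bf virtual lift} of $\psi$ is a lift $\psi'$ of a positive power of $\psi$ to a connected finite cover $\Sigma'$. Every finite cover carries one, and any two on the same cover have a common power. A polynomial in $\bZ[t]$ is {\bf strongly irreducible} if it is irreducible over $\bQ$ and no ratio of two distinct roots is a root of unity. In degree at least two, such a polynomial satisfies all three Casson--Bleiler conditions.

\begin{thm}\label{t:main}
Let $\psi\in\Mod(\Sigma)$ be pseudo-Anosov, let $\Sigma_0\to\Sigma$ be a finite cover, and let $\eps>0$. There is a virtual lift $\psi'$ of $\psi$ to a finite cover $\Sigma'$ of $\Sigma_0$ whose characteristic polynomial on $H_1(\Sigma',\bQ)$ has a strongly irreducible factor with more than $(1-\eps)\,b_1(\Sigma')$ roots off the unit circle.
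\end{thm}

The factor cannot be the whole polynomial, because the homology of the base gives an invariant subspace. Theorem \ref{t:main} says that this obstruction, which is the one found in \cite{K}, can be confined to an arbitrarily small part of the homology.

\begin{thm}\label{t:criterion}
A class $\psi\in\Mod(\Sigma)$ is pseudo-Anosov if and only if it has a virtual lift to a finite cover $\Sigma'$ of the mod $2$ homology cover of $\Sigma$ whose characteristic polynomial has a strongly irreducible factor of degree greater than $\frac23 b_1(\Sigma')$.
\end{thm}

For an arbitrary $\psi$, let $\Sigma_{pA}$ be the union of the pseudo-Anosov pieces in its canonical decomposition. Let $u(\psi,\Sigma')$ be the proportion of the eigenvalues of a virtual lift on $H_1(\Sigma',\bC)$ which lie off the unit circle.

\begin{thm}\label{t:proportion}
For every $\psi\in\Mod(\Sigma)$,
\[
\limsup_{\Sigma'\to\Sigma}\,u(\psi,\Sigma')=\frac{\chi(\Sigma_{pA})}{\chi(\Sigma)},
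\]
where the upper limit is taken over the directed set of finite covers of $\Sigma$.
\end{thm}

In this notation, the theorem of Liu and Hadari says that $u(\psi,\Sigma')>0$ for some $\Sigma'$ when $\Sigma_{pA}$ is nonempty. The covers in Theorem \ref{t:main} cannot in general be regular, and we do not obtain a criterion using only $p$-covers; see Section \ref{s:questions}.

Here is an outline. In Section \ref{s:round} we perturb the fibration of a finite cover of the mapping torus to a circle-valued function with one critical circle. In further covers its level surfaces have many components, and a local system can be twisted independently along each one. Section \ref{s:invariant} shows that these twists act irreducibly on homology. In Section \ref{s:alexander} we deduce that the Alexander polynomial of a long cyclic cover is nearly irreducible and has few zeros on the unit torus. The theorems follow in Section \ref{s:nt} by specializing at roots of unity.

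\section{Acknowledgements}
Several ideas below come from earlier work. Hadari \cite{H2}, Liu \cite{Liu} and Sun \cite{Sun} study homological eigenvalues by specializing multivariable polynomials at roots of unity, and the first two make use of homologically extremal periodic orbits. Surfaces transverse to a suspension flow which are not fibers were studied by Cooper, Long and Reid \cite{CLR}. The function of Section \ref{s:round} is a Lyapunov $1$-form in the sense of \cite{FKLZ}, and its construction uses a ping-pong argument of the kind found in \cite{Gi}. The last step of Lemma \ref{l:functions} is due to Minasyan \cite{Mi}. Deducing nonzero Lyapunov exponents of random transfer matrices from their Zariski closure is the method of Gol'dsheid and Margulis \cite{GM}.

\section{Generalities on separability and twisted homology}
Let $G$ be the fundamental group of a closed hyperbolic $3$-manifold. We use two consequences of Agol's theorem \cite{A}.
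\begin{itemize}
\item[(S1)] A product of two finitely generated subgroups of $G$ is closed in the profinite topology \cite{MM}. In particular every finitely generated subgroup $\Lambda$ is separable, so every compact subset of $\bH^3/\Lambda$ embeds in a finite cover of $\bH^3/G$.
\item[(S2)] Cyclic subgroups of $G$ are virtual retracts \cite{A,HW}. Hence, given finitely many essential closed curves, there is a regular finite cover with an integral cohomology class which is nonzero on all of their elevations.
\end{itemize}

Let $\Gamma$ be the kernel of a nonzero homomorphism $G\to\bZ$. A {\bf level} is the intersection of $\Gamma$ with a finite index normal subgroup of $G$. A function on a $\Gamma$-set has {\bf finite level} if it is invariant under some level.

\begin{lemma}\label{l:functions}
Let $E,E_1,E_2$ be $\Gamma$-sets with finitely many orbits and finitely generated stabilizers, and let $E\to E_1\times E_2$ be an equivariant injection. Then every function of finite level on $E$ is a finite sum of products of functions of finite level on $E_1$ and $E_2$.
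\end{lemma}
\begin{proof}
Complete $\Gamma$ and the three sets with respect to the levels. An algebra of locally constant functions which separates the points of a profinite set contains all locally constant functions. So it suffices to show that $\widehat E\to\widehat E_1\times\widehat E_2$ is injective.

Suppose that $xa$ and $b$ have the same image, where $x\in\widehat\Gamma$ and $a=(a_1,a_2)$, $b=(b_1,b_2)$ lie in $E$. After translating $a$ we may assume $a_1=b_1$. Let $H_i$ be the stabilizer of $a_i$, so that $x\in\overline H_1$. Then $b_2=ga_2$ with $g\in\overline H_1\overline H_2\cap\Gamma=H_1H_2$, by (S1). Translating $a$ by an element of $H_1$, we may therefore assume that $a=b$ and $x\in\overline H_1\cap\overline H_2$.

Given a level $K$, write $x=hk$ with $h\in H_1$ and $k\in\overline{H_1\cap K}$. By (S1) again, $h\in H_2(H_1\cap K)$, and so $h\in(H_1\cap H_2)K$. Thus $x$ fixes the image of $a$ in $K\backslash E$ for every $K$.
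\end{proof}

Local systems will be finite dimensional and complex. A closed curve $b$ is {\bf good} for a local system $L$ if no eigenvalue of its holonomy $h_b$ is a root of unity. Goodness passes to subquotients of $L$ and is preserved by pulling back to a finite cover and pushing forward again. A good curve is acyclic. Hence if $\al$ is a multicurve of good curves on a closed oriented surface $S$, then
\[
H_1(S\setminus\al;L)=H_1(S;L)=H_1(S,\al;L).
\]
To pass from right to left, one closes up a relative cycle along parallel copies of the curves of $\al$. An endpoint at $x\in b$ with coefficient $v$ is closed up by a chain whose coefficient at $x'\in b$ is
\begin{equation}\label{e:close}
\pm\,\tau_{x'x}(1-h_b)^{-1}v,
\end{equation}
where $\tau_{x'x}$ is parallel transport forward along $b$ from $x$ to $x'$.

\begin{lemma}\label{l:unique}
Let $R$ be a compact oriented surface, each component of which has negative Euler characteristic and contains a good curve. For sub-local systems $L',L''\subset L$, the groups $H_1(R;L')$ and $H_1(R;L'')$ embed in $H_1(R;L)$, and the first lies in the second if and only if $L'\subset L''$.
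\end{lemma}
\begin{proof}
We may assume $R$ is connected. On subquotients of $L$ we have $H_0=H_2=0$. So $H_1$ is exact, and its dimension is $|\chi(R)|$ times the rank.
\end{proof}

\section{A circle-valued function with one critical orbit}\label{s:round}
Until Section \ref{s:nt}, $M$ is the mapping torus of a pseudo-Anosov homeomorphism of a closed surface of genus at least two, and $0<\eps<1/2$. By Thurston's theorem $M$ is hyperbolic. Let $\phi\colon M\to\bR/\bZ$ be the fibration. A dot denotes the derivative along the suspension flow, so $\dot\phi=1$. All functions in this section are continuous and have a continuous derivative along the flow; for cutoff functions this is arranged by averaging along the flow. We use the same letter for a circle-valued function, its cohomology class, and their pullbacks. The Thurston norm is denoted by $\|\cdot\|$.

\begin{prop}\label{p:round}
There are a finite cover $W_1\to M$, a closed orbit $\gamma\subset W_1$ and a function $h\colon W_1\to\bR/\bZ$ such that:
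\begin{enumerate}
\item $\dot h>0$ outside $\gamma$;
\item $\gamma$ has a neighborhood $S^1\times D^2$ in which the flow is $\partial_\theta+a(x\partial_x-y\partial_y)$ and $h=A\arctan(x^2-y^2)$, for constants $a,A>0$;
\item on $W_1$ we have $\phi(\gamma)\leq\eps\|\phi\|$ and $\|\phi-h\|\leq\eps\|\phi\|$.
\end{enumerate}
\end{prop}
\begin{proof}
Lift a nonsingular closed orbit to a flow line $\widetilde\gamma\subset\bH^3$. Let $g\in\pi_1(M)$ translate $\widetilde\gamma$ forward and preserve its four half-leaves. By Kahn and Markovic \cite{KM} (see \cite{CF} for this formulation), there is a closed orientable quasi-Fuchsian surface subgroup $F<\pi_1(M)$ whose limit circle separates the fixed points of $g$.

Write $|\lambda|=d(o,\lambda o)$ for a basepoint $o$. Gromov products at $o$ between points of $Fo$ and of $\langle g\rangle o$ are bounded. After replacing $g$ by a power, the local-to-global principle for broken geodesics gives a constant $C$ with the following property. If $\lambda_1,\ldots,\lambda_k$ are nontrivial and lie alternately in $F$ and $\langle g\rangle$, and $|\lambda_i|\geq C$ whenever $\lambda_i\in F$ and $1<i<k$, then
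\begin{equation}\label{e:pingpong}
|\lambda_1\cdots\lambda_k|\geq\tfrac12\sum_i|\lambda_i|-C.
\end{equation}

Put $\ell=\phi(g)$. Let $H$ be the union of the convex hull of the limit circle with the side containing the repelling point of $g$. Average $\min(1,d(\cdot,H)/w)$ along the flow for unit time. For large $w$ this gives an $F$-invariant function $u$ with $\ell|\dot u|\leq1/2$, which is locally constant and equal to $0$ or $1$ outside an $F$-cocompact closed set $N$.

\emph{The model on a solid torus.} The sum $\eta_0=\sum_{k\in\bZ}u\circ g^k$ is well defined modulo $\bZ$ on $\bH^3/\langle g\rangle$, and has degree one on $\gamma=\widetilde\gamma/\langle g\rangle$. So $\phi-\ell\eta_0$ lifts to a real function $h_0$. By \eqref{e:pingpong}, the sets $N\cap g^kN$ with $k\neq0$ are compact and almost all empty. Choose a compact neighborhood $U_0$ of $\gamma$ which contains their images.

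In the universal cover, regarded as the product of the universal cover of the fiber with $\bR$, measure the distance to $\widetilde\gamma$ with respect to each of the two invariant transverse measures. At height $\theta$ multiply these distances by $e^{a\theta}$ and $e^{-a\theta}$, where $e^a$ is the dilatation. We obtain $g$-invariant functions $x,y\geq0$ with $\dot x=ax$ and $\dot y=-ay$. They vanish together only on $\widetilde\gamma$, near which they are the absolute values of linear coordinates. The bounded function $h_1=\arctan(x^2-y^2)$ thus has $\dot h_1>0$ off $\gamma$.

Let $\kappa$ be a cutoff function supported in $U_0$ and equal to $1$ near $\gamma$. For large $A$, the function $(1-\kappa)h_0+Ah_1$ has positive derivative on $U_0\setminus\gamma$. Let $\kappa'$ be a compactly supported cutoff function, equal to $1$ near $U_0$, which varies so slowly that $A|h_1\dot\kappa'|\leq1/4$. Put $h_2=-\kappa h_0+A\kappa'h_1$, and let $U$ be the support of $\kappa'$. Outside $U_0$ we have $\dot h_2\geq-1/4$.

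\emph{Closing up.} Let $\widetilde U\subset\bH^3$ be the preimage of $U$. Choose a finite index subgroup $F_0<F$ whose nontrivial elements are all very long, and let $\Lambda=\langle g,F_0\rangle$. By \eqref{e:pingpong}, $\Lambda$ is a free product, so it has infinite index. The same estimate shows that for $\lambda\in\Lambda$:
\begin{itemize}
\item if $\lambda N$ meets $N$, then $\lambda\in F_0\langle g\rangle F_0$;
\item if $\lambda N$ meets $\widetilde U$, then $\lambda\in\langle g\rangle F_0$;
\item if $\lambda\widetilde U$ meets $\widetilde U$, then $\lambda\in\langle g\rangle$.
\end{itemize}
Indeed, in each case a counterexample would give a word of bounded displacement containing a nontrivial syllable from $F_0$.

By (S1), the compact image of $N\cup\widetilde U$ in $\bH^3/\Lambda$ embeds in finite covers $W_1$ of arbitrarily large degree. Define $\eta\colon W_1\to\bR/\bZ$ by summing $u\circ\lambda^{-1}$ over $\lambda\in\pi_1(W_1)/F_0$. Then $U$ embeds in $W_1$, we have $\eta=\eta_0$ on $U$, and at each point outside $U_0$ at most one summand is not locally constant. Hence $h=\phi-\ell\eta+h_2$ satisfies (1) and (2).

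The class $\phi-h=\ell\eta$ is dual to a fixed closed surface in $\bH^3/\Lambda$, which we may include in the compact set being embedded. Since $\|\phi\|$ grows with the degree of $W_1$, we obtain (3).
\end{proof}

Let $W$ be any finite cover of $W_1$. The components of the preimage of $\gamma$ are its {\bf critical circles}. The estimates (3) persist on $W$, with $\phi(\gamma)$ replaced by the sum over the critical circles. Let $\Gamma<G=\pi_1(W)$ be the kernel of $h$, and let $\tW$ be the corresponding infinite cyclic cover. Lift $h$ to $\widetilde h\colon\tW\to\bR$. A generator of the deck group shifts $\widetilde h$ by an integer $d\geq1$. For $j\in\bZ$ put
\[
S_j=\widetilde h^{-1}(j-\tfrac12),\qquad B_j=\widetilde h^{-1}(j),\qquad N_j=\widetilde h^{-1}[j-\tfrac12,j+\tfrac12].
\]
Each $S_j$ is a closed oriented surface, whose components we call {\bf sheets}. Cutting $B_j$ along its critical circles gives a compact surface, whose components we call {\bf pages}. Four page boundaries meet along each critical circle.

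Cut off the term $\partial_\theta$ of the flow near the critical circles. As for any Morse--Bott function, the resulting flow exhibits $N_j$ as the double mapping cylinder of maps $S_j\to B_j\leftarrow S_{j+1}$. Let $c_j^+\subset S_j$ and $c_{j+1}^-\subset S_{j+1}$ be the preimages of the critical circles. Their complements are both identified with the union of the pages, which gives a homeomorphism
\[
\theta_j\colon S_j\setminus c_j^+\to S_{j+1}\setminus c_{j+1}^-.
\]
If the pages at a critical circle are numbered cyclically, then $S_j$ joins $1$ to $2$ and $3$ to $4$, while $S_{j+1}$ joins $2$ to $3$ and $4$ to $1$.

\begin{lemma}\label{l:topology}
\begin{enumerate}
\item Every sheet is $\pi_1$-injective and contains a curve homotopic to a critical circle. Every page has negative Euler characteristic.
\item No nontrivial element of $G$ preserves two distinct lifts of critical circles to $\bH^3$.
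\item A lift of a page to $\bH^3$ is determined by the lifts of sheets immediately below and above it.
\item There is an $m$, depending only on $W_1$, such that no nontrivial element of $G$ preserves $m$ distinct lifts of sheets.
\item $\Gamma$ is not finitely generated.
\end{enumerate}
\end{lemma}
\begin{proof}
A lift of a power of a pseudo-Anosov map to the universal cover has at most one fixed point, which gives (2).

A sheet missing $c_j^+$ flows onto a sheet of $S_{j+1}$. This cannot continue forever, since it would sweep out an open and closed subset of $W$ missing the critical circles. So every sheet is parallel to one which contains a curve of some $c_j^+$. Critical circles are essential, so no page is a disk or a sphere.

Give the pages nonpositively curved metrics in which all boundary curves are geodesics of length one. Then $S_j\to B_j\leftarrow S_{j+1}$ are local isometries into a locally CAT(0) space. So $W$ is a graph of spaces with injective edge maps, and the sheets and the components of $B_j$ are $\pi_1$-injective. A torus page would contradict hyperbolicity, and an annular page would contradict (2). This proves (1).

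The universal cover of a component of $B_j$ is a tree of pages, in which the lifts of sheets are convex. At a critical line, a lower sheet and an upper sheet share only one page. This proves (3).

A sheet omits two of the four pages at each critical line that it contains. Hence every sheet group has infinite index in $\Gamma$. If $\Gamma$ were finitely generated it would be a surface group by Stallings' fibration theorem, which is therefore impossible. This proves (5). A virtual fiber subgroup contained in $\Gamma$ has finite index in $\Gamma$, so the sheet groups are quasi-Fuchsian, by the theorem of Thurston and Bonahon (see \cite{Ca}). Their convex hulls, indexed by the lifts of sheets, form a locally finite family invariant under $\pi_1(W_1)$, which thus has bounded multiplicity. An element preserving a lift has its axis in the corresponding hull, and (4) follows.
\end{proof}

\section{Invariant subspaces in the homology of the infinite cyclic cover}\label{s:invariant}
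Let $L$ be a local system on $\tW$ for which the critical circles are good. Then $S_j$, $B_j$ and $S_{j+1}$ all have the homology of the union of the pages. Hence
\[
H_1(\tW;L)=H_1(S_j;L)\quad\text{for every }j.
\]
In particular each sheet defines a projection of $H_1(\tW;L)$ onto the homology of that sheet. We call these the {\bf sheet projections}.

Given $\xi\in H^1(W,\bZ)$, a {\bf generic character} is a character $t^\phi s^\xi$, where $t,s\in S^1$ are multiplicatively independent.

\begin{prop}\label{p:irreducible}
There are a finite cover $W$ of $W_1$ and a class $\xi\in H^1(W,\bZ)$ with the following properties. Every $N_j$ has at least three components. If $\rho$ is a direct sum of generic characters, then every subspace of $H_1(\tW;\rho)$ preserved by all sheet projections equals $H_1(\tW;\rho')$ for a sub-local system $\rho'\subset\rho$ on $\tW$.
\end{prop}

We begin by choosing $\xi$. Let $\al,\beta$ be geodesic multicurves on a hyperbolic surface. Let $\Phi(\al,\beta)$ be the subsurface filled by their curves which cross. It is a regular neighborhood of the union of these curves, together with its complementary disks. Let $\al*\beta$ be the multicurve formed, up to isotopy, by $\beta$, by $\partial\Phi(\al,\beta)$, and by the curves of $\al$ which do not cross $\beta$.

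For each $i\in\bZ$ define multicurves $\al_{i,j}\subset S_j$, for $j\geq i$, by
\[
\al_{i,i}=\emptyset,\qquad
\al_{i,j+1}=c_{j+1}^-\cup\theta_j\big((\al_{i,j}*c_j^+)\setminus c_j^+\big).
\]
The curves of $\al_{i,j}$ and $\al_{i,j}*c_j^+$ with $j\leq i+3m$ have finitely many images in $W$ up to homotopy, and the construction commutes with finite covers. By (S2) we can fix $W$ and $\xi$ so that $\xi$ is nonzero on all of these curves. They are then good for every direct sum $\rho$ of generic characters. The cover in the proposition will be a further cover of this $W$.

For a level $K$, let $\tW_K\to\tW$ be the corresponding finite cover, and let $L_K$ be the pushforward of $\rho$ from $\tW_K$ to $\tW$. Put
\[
V_K=H_1(\tW_K;\rho)=H_1(\tW;L_K).
\]
A subspace $I\subset V_K$ is {\bf invariant} if it is preserved by the sheet projections of $\tW_K$. It is {\bf uniform} on a subsurface $R\subset S_j$ with good boundary if $I\cap H_1(R;L_K)=H_1(R;L')$ for a sub-local system $L'$ of $L_K|_R$.

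Let $\cD(R)$ be the algebra of functions which are locally constant on the preimage of $R$ in some $\tW_K$. If $\al\subset S_j$ is a multicurve of good curves, then each $f\in\cD(S_j\setminus\al)$ acts on $V_K=H_1(S_j\setminus\al;L_K)$ once $K$ is small enough. We say that $\al$ {\bf splits} if each such $f$ preserves every invariant subspace of $V_K$ for all sufficiently small $K$. Here and below, how small $K$ must be is independent of $\rho$.

The empty multicurve splits by definition. By Lemmas \ref{l:functions} and \ref{l:topology}(3), functions on pages are generated by functions on sheets. So every $c_j^+$ splits.

\begin{lemma}\label{l:cross}
Suppose that $\al,\beta\subset S=S_j$ split, and that $\xi$ is nonzero on all curves of $\al$ and of $\al*\beta$. Then $\al*\beta$ splits. Moreover, for all sufficiently small $K$, every invariant subspace $I\subset V_K$ is uniform on $\Phi=\Phi(\al,\beta)$.
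\end{lemma}
\begin{proof}
Call a component of $S\setminus(\al\cup\beta)$ a \emph{region}. Call an arc of $\beta$ between consecutive crossings an \emph{edge}, and an arc of $\al$ between consecutive crossings a \emph{rung}.

\emph{Step 1: operators attached to regions.} Let $f\in\cD(S\setminus(\al\cup\beta))$. If a cycle is disjoint from $\al$, its product with $f$ is a cycle relative to $\beta$. This defines an operator $\pi_f$ on $V_K$. Exchanging $\al$ and $\beta$ defines $\pi'_f$.

In the universal cover of $S$, a region is the intersection of a component of the complement of $\al$ with one of the complement of $\beta$, since both are convex. By Lemma \ref{l:functions} we can write $f=\sum f_ig_i$ with $f_i\in\cD(S\setminus\al)$ and $g_i\in\cD(S\setminus\beta)$. Then $\pi_f=\sum g_i\circ f_i$ and $\pi'_f=\sum f_i\circ g_i$. So both operators preserve $I$ when $K$ is small. We will use only finitely many functions $f$.

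\emph{Step 2: an auxiliary cover.} Distinct lifts of closed geodesics diverge. So there is an $\ell$ such that, in the universal cover, fewer than $\ell$ edges join any two lines over $\al$, and fewer than $\ell$ rungs join any two lines over $\beta$. Fix a radius much larger than $\ell$ times the length of any edge or rung. By (S1) there is a level $K_1$ such that every ball of this radius embeds in the preimage $\widehat S$ of $S$ in $\tW_{K_1}$, and distinct lines or regions meeting the ball have distinct images in $\widehat S$. All smaller levels have the same property.

In Steps 3 to 5 we work on $\widehat S$, with the preimages of $\al$, $\beta$ and $\Phi$. We orient all curves, and let $L$ be the pushforward of $\rho$ from level $K$ to $\widehat S$. For an edge $x$, let
\[
\partial_x\colon V_K=H_1(\widehat S\setminus\al;L)\to L_x,\qquad
[x]\colon L_x\to H_1(\widehat S,\al;L)=V_K
\]
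be the intersection with $x$, and the class of $x$ with a given coefficient. Put $J_x=\partial_xI$ and $A_x=[x]^{-1}(I)$.

\emph{Step 3: transport along $\beta$.} Let $x$ be an edge on a curve $b$, and let $x'$ be the edge $\ell$ or $\ell+1$ places ahead of it. We claim that
\begin{equation}\label{e:beta}
\tau_{x'x}(1-h_b^2)^{-1}J_x\subset A_{x'}.
\end{equation}
Let $R\neq R'$ be the regions to the left of $x$ and $x'$. Consider the graph $\mathcal T$ whose vertices are the regions and whose edges are the rungs. Let $\sigma$ be the mod $2$ chain in $\mathcal T$ formed by the rungs on the left of $b$ between $x$ and $x'$. The mod $2$ homology covers of the components of $\mathcal T$ induce a finite cover $S^*$ of $\widehat S\setminus\beta$. By (S1), the cover of $\widehat S\setminus\beta$ at some level factors through $S^*$. So Step 1 applies to the indicator functions of the regions of $S^*$.

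Each lift $R_*$ of $R$ determines a lift $R'_*$ of $R'$, reached by a path with mod $2$ chain $\sigma$. Consider
\[
\Theta=\sum_{R_*}\pi'_{R'_*}\circ\pi_{R_*}.
\]
To apply a summand to a cycle, we intersect it with $R_*$, close it up along $\partial S^*$, and intersect the result with $R'_*$. By \eqref{e:close}, we get one term for each pair consisting of a side of $R_*$ and a side of $R'_*$ on a common boundary circle of $S^*$.

The path along that circle between the two sides has mod $2$ chain $\sigma$, so it meets every rung of $\sigma$. The far ends of these rungs lie on at least two different curves, neither of which is $b$. So the circle lies over the left side of $b$. That side meets each rung at most once, so the circle covers it twice. The equality of chains, together with $R\neq R'$, now forces the two sides to be a lift of $x$ and the next lift of $x'$. Summing over the lifts of $x$ gives
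\[
\Theta=\pm[x']\,\tau_{x'x}(1-h_b^2)^{-1}\partial_x.
\]
Since $\Theta$ preserves $I$, this proves \eqref{e:beta}.

\emph{Step 4: transport along $\al$.} Let $x$ have an end on a curve $a$ of $\al$. Let $y$ be the edge which leaves $a$ on the same side, $\ell$ or $\ell+1$ places ahead. In the universal cover the far ends of $x$ and $y$ lie on different lines, since otherwise all the edges between them would join the same two lines. So in $\widehat S$ they lie on two different curves, both different from $a$. By \eqref{e:close}, $\partial_y[x]=\pm\tau_{yx}(1-h_a)^{-1}$. Hence
\begin{equation}\label{e:alpha}
\tau_{yx}(1-h_a)^{-1}A_x\subset J_y.
\end{equation}

\emph{Step 5: uniformity.} Summing dimensions over all edges in \eqref{e:beta}, and over all ends of edges in \eqref{e:alpha}, gives
\[
\sum\dim J_x\leq\sum\dim A_x\leq\sum\dim J_x.
\]
So all these inclusions are equalities. Comparing the distances $\ell$ and $\ell+1$ in \eqref{e:beta} shows that the spaces $A_x$ are parallel along each curve $b$. They are therefore invariant under $h_b$, and \eqref{e:beta} gives $J_x=A_x$. The same comparison in \eqref{e:alpha} shows that they are parallel along each curve $a$. They thus define a sub-local system $L'$ on the union of the crossing curves, and it extends over $\Phi$.

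The classes $[x]L'_x$ span $H_1(\Phi,\al;L')=H_1(\Phi;L')$, so this space lies in $I$. Conversely, the $\Phi$-component of an element of $I$ has zero intersection with every edge, modulo $L'$. Its image in $H_1(\Phi;L/L')$ therefore comes from the complement of $\al\cup\beta$ in $\Phi$. This complement consists of disks and acyclic annuli, so the image is zero. Thus $I$ is the direct sum of $H_1(\Phi;L')$ and a subspace supported outside $\Phi$. Pushing $L'$ forward to $S$ shows that $I$ is uniform on $\Phi$.

Finally, let $f\in\cD(S\setminus(\al*\beta))$, and choose $K_1$ so that $f$ is defined on $\widehat S$. Then $f$ preserves $H_1(\Phi;L')$. Outside $\Phi$, the complementary pieces of $\al*\beta$ are isotopic to regions, and $f$ acts there as one of the operators of Step 1. So $\al*\beta$ splits.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:irreducible}]
By Lemma \ref{l:cross} and induction, $\al_{i,j}$ and $\al_{i,j}*c_j^+$ split for $j\leq i+3m$. Up to deck translation there are only finitely many such pairs $(i,j)$. So we can fix one level $K$ at which every invariant subspace $I$ decomposes along all of these multicurves, and is uniform on all of the subsurfaces $\Phi(\al_{i,j},c_j^+)$. By Lemma \ref{l:topology}(5), the group of a component of $N_j$ has infinite index in $\Gamma$. By (S1) we may therefore also assume that each $N_j$ has at least three components at level $K$.

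Each complementary piece of $\al_{i,j}*c_j^+$ lies, up to isotopy, either in $\Phi(\al_{i,j},c_j^+)$ or in a piece of $\al_{i,j}$. Uniformity passes to smaller pieces and is preserved by $\theta_j$. So a piece of $\al_{i,j}$ on which $I$ is not uniform has been carried through pages all the way from $S_i$. By Lemma \ref{l:topology}(4), there are no such pieces for $j\geq i+m$.

For $i+m\leq j\leq i+3m$, we thus have a sub-local system on each piece of $\al_{i,j}$. Call a curve of $\al_{i,j}$ a \emph{wall} if the systems on its two sides differ along it. Apply Lemma \ref{l:unique} to the pieces into which $\al_{i,j}$ cuts $\Phi(\al_{i,j},c_j^+)$. It shows that these systems agree there with the single system on $\Phi(\al_{i,j},c_j^+)$. So no wall crosses $c_j^+$, and passing to $\al_{i,j}*c_j^+$ does not change the walls. Hence a wall on $S_j$ either belongs to $c_j^+$ or is carried by $\theta_j$ to a wall on $S_{j+1}$. Every other wall on $S_{j+1}$ belongs to $c_{j+1}^-$.

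Follow a wall on $S_{i+2m}$ backward and forward. By Lemma \ref{l:topology}(4), it ends on a critical circle within $m$ steps in each direction. This gives a homotopy between critical circles at different heights, contradicting Lemma \ref{l:topology}(2). So $I$ is uniform on $S_{i+2m}$, for every $i$.

By Lemma \ref{l:unique}, the resulting systems on $S_j$ and $S_{j+1}$ agree on the pages. They therefore fit together to give $L'\subset L_K$ on $\tW$ with $I=H_1(\tW;L')$. The same lemma shows that $L'|_{S_j}$ is preserved by the indicator functions of the sheets of $\tW_K$.

Let $K^*\supset K$ be the kernel of the action of $\Gamma$ on the sheets of $\tW_K$. It is normal in $G$, and $\tW_{K^*}$ has the same sets of sheets and of components of the $N_j$ as $\tW_K$. Pullback embeds $L_{K^*}$ in $L_K$, so the conclusion above applies to invariant subspaces of $V_{K^*}$. The group $\Gamma/K^*$ acts faithfully on the sheets. Hence the parallel transports of their indicator functions separate the points of a fiber of $\tW_{K^*}\to\tW$. A sub-local system of $L_{K^*}$ preserved by these functions is therefore the pushforward of a sub-local system of $\rho$ on $\tW_{K^*}$.

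Choose $g\in G$ generating $G/\Gamma$. The cover of $W$ with group $K^*\langle g\rangle$ has infinite cyclic cover $\tW_{K^*}$, and has the required properties.
\end{proof}

\section{Alexander polynomials of long cyclic covers}\label{s:alexander}
Fix $W$ and $\xi$ as in Proposition \ref{p:irreducible}. For a generic character $\rho$, put $V=H_1(\tW;\rho)$. Its dimension is $N=|\chi(S_j)|\geq6$. Let $D_j<GL(V)$ be the torus which multiplies the homology of each sheet of $S_j$ by a scalar. Let $T\in GL(V)$ be induced by the deck transformation which lowers $\widetilde h$ by $d$, so that $TD_{j+d}T^{-1}=D_j$.

\begin{lemma}\label{l:dense}
For $n\geq N^2$, the product $D_{nd}\cdots D_1$ is Zariski dense in $GL(V)$.
\end{lemma}
\begin{proof}
The tori $D_j$ generate a connected algebraic group, whose Lie algebra $\mathfrak h$ is generated by the sheet projections. By Proposition \ref{p:irreducible} it acts irreducibly. So $\mathfrak h$ is the sum of the scalars and of simple ideals, and $V$ is a tensor product of representations of these ideals.

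A projection has only two eigenvalues, so modulo scalars it lies in one simple ideal. Two projections with zero product must lie in the same ideal. This applies to two sheets of $S_j$, and to sheets of $S_j$ and $S_{j+1}$ in different components of $N_j$. So there is only one simple ideal $\mathfrak s$.

We use the classification of irreducible representations of a simple Lie algebra in which some semisimple element has exactly two eigenvalues \cite[\S3]{Se}. Either the two eigenspaces always have equal dimension, or $\mathfrak s=\mathfrak{sl}(U)$ and $V=\bigwedge^kU$. In the latter case, if $1<k<\dim U-1$, the element has an eigenspace of codimension one in $U$.

We have three nonzero projections with pairwise zero products, which excludes the first case. If $1<k<\dim U-1$, diagonalize them simultaneously on $U$. Each projects onto the monomials containing, or omitting, a fixed basis vector. Two such projections have zero product only if they are complementary, so this case is also excluded. Hence $\mathfrak h=\mathfrak{gl}(V)$.

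The closures $Z_n$ of $D_{nd}\cdots D_1$ are irreducible and increasing, so $Z_n=Z_{n+1}$ for some $n\leq N^2$. Then $T^{-1}Z_nT\subset Z_{n+1}=Z_n$, with equality by dimension. Also $D_jZ_n=Z_n$ for $nd<j\leq(n+1)d$, and hence for all $j$ by conjugation. So $Z_n=GL(V)$.
\end{proof}

Let $W^{(n)}=\tW/\langle T^n\rangle$. Attach a variable to each sheet of $S_1,\ldots,S_{nd}$, and write $z$ for the collection of these variables. Put $y=(s,z)\in(\bC^*)^r$. Then $(t,y)$ defines a character of $\pi_1(W^{(n)})$, namely $t^\phi s^\xi$ multiplied by the variable of a sheet each time that sheet is crossed positively.

Let $P\in\bZ[t^{\pm1},y^{\pm1}]$ be the corresponding specialization of the Alexander polynomial of $W^{(n)}$. The classes $\phi$ and $h$ are independent, so $b_1(W^{(n)})\geq2$ and $P$ is the Reidemeister torsion of this character \cite{Tu}. We compute it in two ways, writing $\doteq$ for equality up to a signed monomial.

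First, let $\phi(\pi_1(W^{(n)}))=\delta\bZ$. The integer $\delta$ is bounded independently of $n$, because the critical circles lift. Let $Y$ be a connected fiber of $\phi$ and $f$ its monodromy. Put $b=\|\phi\|=\delta|\chi(Y)|$, which is proportional to $n$. When the character is nontrivial on $Y$,
\begin{equation}\label{e:fiber}
P\doteq\det\big(1-t^\delta f_*\mid H_1(Y;y)\big).
\end{equation}
In particular $P$ has degree $b$ in $t$, and its extreme coefficients are signed monomials.

Second, cut $W^{(n)}$ along $S_1$. The result is obtained from a collar of $S_1$ by attaching one round $1$-handle for each critical circle. The multiplicativity of torsion gives
\begin{equation}\label{e:round}
P\doteq\prod_\gamma\big(1-t^{\phi(\gamma)}s^{\xi(\gamma)}\big)\cdot\det(1-X_n),
\qquad X_n=T^nz_{nd}\cdots z_1.
\end{equation}
Here $\gamma$ runs over the critical circles of $W^{(n)}$, and $z_j\in D_j$ is given by the variables of $S_j$.

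Regard $P$ as a Laurent polynomial in $z$, and let $Q$ be its quotient by the greatest common divisor of its coefficients in $\bZ[t^{\pm1},s^{\pm1}]$. By \eqref{e:fiber} we can normalize it as
\[
Q=\sum_{i=0}^Dc_i(y)\,x^i,\qquad x=t^\delta,\quad c_0=1,\quad c_D=\pm y^\mu\quad(\mu\in\bZ^r).
\]

\begin{prop}\label{p:poly}
For all sufficiently large $n$:
\begin{enumerate}
\item $D\geq(1-\eps)|\chi(Y)|$;
\item $Q(x,y^k)$ is irreducible over $\bC$ for every $k\geq1$;
\item the indices $i$ with $c_i\neq0$ have greatest common divisor $1$;
\item $2\mu\notin D\bZ^r$;
\item the number of distinct roots of $Q(\cdot,y)$ on the unit circle, averaged over $y\in(S^1)^r$, is at most $2\eps|\chi(Y)|$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The product over $\gamma$ in \eqref{e:round} is one of the coefficients of $P$ as a polynomial in $z$. So it is divisible by $P/Q$. Its degree in $t$ is at most $\eps b$, by Proposition \ref{p:round}(3).

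(2) Fix $(t,s)$ defining a generic character, and replace $z$ by $z^k$. By Lemma \ref{l:dense} we can divide the variables into two groups so that $X_n=T^nA(z')B(z'')$, where $A$ and $B$ are dominant maps to $GL(V)$. Up to a unit, $\det(1-X_n)$ equals $\det(A(z')-C)$, where $C=T^{-n}B(z'')^{-1}$.

For a general matrix $C$, the function $\det(A(z')-C)$ is irreducible. To see this, fix general values for all rows of $C$ but the first, and let the first row vary. We get a linear system on the $z'$-torus. Its base locus is where the last $N-1$ rows of $A-C$ are dependent, and this has codimension at least two. The cofactors of the first row define a dominant rational map to $\mathbb P^{N-1}$, and $N\geq3$. By Bertini's theorem the general member is reduced and irreducible.

Since $C(z'')$ is dominant, in any factorization of $\det(1-X_n)$ one factor is, up to a unit, a function of $z''$ alone. It has no zeros, because $\det(A(z')-C)$ never vanishes identically in $z'$. So it is a unit, and $\det(1-X_n)$ is irreducible in $z$.

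This holds for a Zariski dense set of $(t,s)$. So in any factorization of $Q(x,y^k)$, one factor is independent of $z$ up to a unit. It is then a unit, since the coefficients of $Q$ as a polynomial in $z$ have only finitely many common zeros.

(3) Suppose that $Q$ is unchanged by $t\mapsto\omega t$, where $\omega$ is a root of unity. We must show that $\omega^\delta=1$. Fix a generic character $\rho$, let $\rho'=\omega^\phi\rho$, and use primes for the objects attached to $\rho'$. As polynomials in $z$, the determinants $\det(1-X_n)$ and $\det(1-X'_n)$ are proportional and have constant term $1$. So they are equal. Scaling $z_1$ shows that $\tr X_n=\tr X_n'$ for all $z$.

Let $\mathcal A\subset\End(V)\oplus\End(V')$ be the algebra generated by the sheet projections. The last paragraph of the proof of Lemma \ref{l:dense}, with linear spans in place of closures, shows that $D_{nd}\cdots D_1$ spans $\mathcal A$ when $n\geq2N^2$. The trace identity therefore shows that $\mathcal A$ is a proper subalgebra. Hence the simple $\mathcal A$-modules $V$ and $V'$ are isomorphic.

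Apply Proposition \ref{p:irreducible} to the graph of an isomorphism. It comes from a rank one sub-local system of $\rho\oplus\rho'$ different from both summands. So $\omega^\phi$ is trivial on $\pi_1(\tW)$. It follows that $X_n'$ is a scalar multiple of $X_n$, the scalar being the value of $\omega^\phi$ on a generator of $\pi_1(W^{(n)})/\pi_1(\tW)$. The trace is not identically zero, so this scalar is $1$. Thus $\omega^\delta=1$.

(4) An integer vector $v$ defines a one-parameter subgroup of the $(t,y)$-torus, and hence a cohomology class. The width of the Newton polytope of $P$ in the direction $v$ is at most the Thurston norm of that class, by McMullen's inequality \cite{Mc}. The same holds for the factor $Q$.

Let $v_\phi$ be the direction of $t$. Let $v_h$ have all $z$-coordinates equal to $1$ and its other coordinates equal to $0$. Their classes are $\phi$ and $h$. So the width of $Q$ in the direction $v_\phi-v_h$ is at most $\eps b$. Comparing the monomials $1$ and $t^{\delta D}y^\mu$, we find that the $z$-coordinates of $\mu$ have sum at least $(1-2\eps)b>0$. Each of them has absolute value at most $N$, by \eqref{e:round}. For large $n$ we have $D>2N$, and (4) follows.

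(5) Let $Z$ be the zero set of $Q$ in the compact $(t,y)$-torus $\bR^{r+1}/\bZ^{r+1}$. It is a real algebraic set of codimension at least one. For an integer vector $v$, let $\nu(v)$ be the average, over points $w$ of the torus, of the number of $\theta\in[0,1)$ with $w+\theta v\in Z$. The area formula gives
\[
\nu(v)=\int_Z|\langle v,\mathbf n\rangle|\,dA,
\]
where $\mathbf n$ is the unit normal. So $\nu$ is subadditive. It is also bounded by the width of $Q$ in the direction $v$. Therefore
\[
\nu(v_\phi)\leq\nu(v_h)+\eps b.
\]
The average in (5) equals $\nu(v_\phi)/\delta$, so it suffices to prove that $\nu(v_h)=o(n)$.

Moving in the direction $v_h$ multiplies $X_n$ by a unit scalar which winds $nd$ times. So $\nu(v_h)$ is at most $ndN$ times the probability that $X_n$ has an eigenvalue on the unit circle.

Almost every $(t,s)$ defines a generic character; fix one. The Hermitian intersection form on $V=H_1(S_j;\rho)$ has signature $(N/2,N/2)$. It does not depend on $j$, since it can be computed on the pages. It is preserved by $T$ and by the unitary elements of each $D_j$. Thus $X_n$ is a product of $n$ independent copies of the bounded random element $Tz_d\cdots z_1$ of $U(N/2,N/2)$. By Lemma \ref{l:dense}, its support generates a Zariski dense semigroup.

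For such a random walk, the Lyapunov vector lies in the interior of the Weyl chamber (\cite{GR,GM}; see \cite[Theorem 10.9]{BQ}). The restricted root system here has type $C$, so no Lyapunov exponent on $V$ is zero. By Aoun and Sert \cite{AS}, the logarithms of the moduli of the eigenvalues of $X_n$, divided by $n$, converge almost surely to the Lyapunov exponents. So the probability of an eigenvalue on the unit circle tends to zero. Dominated convergence in $(t,s)$ completes the proof.
\end{proof}

Fix such an $n$. For a prime $p$, let $\zeta$ be a primitive $p$th root of unity. For $v\in(\bZ/p\bZ)^r$, write $\zeta^v=(\zeta^{v_1},\ldots,\zeta^{v_r})$ and put
\[
q_v(x)=\prod_{a=1}^{p-1}Q(x,\zeta^{av})\in\bZ[x].
\]

\begin{lemma}\label{l:specialize}
As $p\to\infty$, the polynomial $q_v$ is strongly irreducible for all but $O(p^{r-1})$ vectors $v$.
\end{lemma}
\begin{proof}
We use the cyclotomic Hilbert irreducibility theorem of Dvornicich and Zannier, in the form given in \cite[Theorem 2.1]{Z}. It says that if $Q(x,y^k)$ is absolutely irreducible for all $k\geq1$, then $Q(\cdot,y)$ is irreducible over the maximal cyclotomic field $\bQ^{ab}$ for all torsion points $y$ outside finitely many proper torsion cosets. So, after discarding $O(p^{r-1})$ vectors, $Q(x,\zeta^v)$ and its Galois conjugates are irreducible over $\bQ^{ab}$.

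If roots of two of these conjugates differ by a root of unity $\omega$, then after applying a Galois automorphism we have
\begin{equation}\label{e:symmetry}
Q(\omega x,\zeta^{av})=Q(x,\zeta^v)
\end{equation}
for some $a\in(\bZ/p\bZ)^*$. It suffices to show that this forces $a=1$ and $\omega=1$.

Let $E$ be the set of exponents $(i,e)\in\bZ\times\bZ^r$ of the monomials $x^iy^e$ of $Q$, and put $k=|E|!$. For $(i,e)\in E$ write $\bar e=De-i\mu$. Some $\bar e$ is nonzero, since otherwise Proposition \ref{p:poly}(3) would give $\mu\in D\bZ^r$. Discard those $v$ at which one of the nonzero polynomials
\[
\langle v,e-e'\rangle,\qquad\langle v,\bar e\rangle^k-\langle v,\bar e'\rangle^k
\]
vanishes modulo $p$, where $(i,e),(i',e')\in E$. Assume that $p>2|E|$ and $p>D$.

Fewer than $p$ distinct $p$th roots of unity are linearly independent over $\bQ$. So no nonzero $c_i$ vanishes at $\zeta^v$. By Proposition \ref{p:poly}(3), equation \eqref{e:symmetry} then gives $\omega\in\bQ(\zeta)$, say $\omega=\pm\zeta^j$. It also gives a permutation $(i,e)\mapsto(i,e')$ of $E$ such that
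\[
a\langle v,e\rangle+ij\equiv\langle v,e'\rangle\pmod p.
\]
This permutation fixes $(D,\mu)$, so $Dj\equiv(1-a)\langle v,\mu\rangle$. Eliminating $j$, we get $a\langle v,\bar e\rangle\equiv\langle v,\bar e'\rangle$. These residues are not all zero, so $a^k\equiv1$. Our choice of $v$ now implies that $\bar e'=\pm\bar e$. Hence $a=\pm1$, and $\bar e'=a\bar e$ throughout.

If $a=-1$, then $D(e+e')=2i\mu$ for all $(i,e)\in E$. This contradicts parts (3) and (4) of Proposition \ref{p:poly}. So $a=1$ and $j\equiv0$. Finally, $\omega=-1$ is excluded by part (3).
\end{proof}

\section{The Nielsen--Thurston classification from one characteristic polynomial}\label{s:nt}
\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose first that $\Sigma$ is closed. Let $M$ be the mapping torus of a virtual lift of $\psi$ to $\Sigma_0$, and carry out the constructions above. The fiber $Y$ covers $\Sigma_0$, and its monodromy is a virtual lift of $\psi$.

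The number of distinct roots of $Q(\cdot,y)$ on the unit circle is a bounded semialgebraic function of $y\in(S^1)^r$, so it is Riemann integrable. By Proposition \ref{p:poly}(5), its average over the points $\zeta^v$ is at most $3\eps|\chi(Y)|$ when $p$ is large. So for at least half of all $v$, the polynomial $q_v$ has at most $6\eps(p-1)|\chi(Y)|$ distinct roots on the unit circle.

Since $h$ is not proportional to $\phi$, the character $\zeta^v$ is trivial on $Y$ for only $O(p^{r-1})$ vectors $v$. By Lemma \ref{l:specialize} we can therefore choose $v$ as above so that this character is nontrivial on $Y$ and $q_v$ is strongly irreducible.

The character defines a cyclic cover of $W^{(n)}$ of degree $p$. This is the mapping torus of a lift $\psi'$ of $f$ to a connected cyclic cover $\Sigma'\to Y$. We have
\[
H_1(\Sigma',\bC)=\bigoplus_{a=0}^{p-1}H_1(Y;\zeta^{av}).
\]
By \eqref{e:fiber}, $q_v$ divides $\det(1-x\psi'_*)$, which is the characteristic polynomial because $\psi'_*$ is symplectic. The polynomial $q_v$ has at least $(1-7\eps)(p-1)|\chi(Y)|$ roots off the unit circle, while $b_1(\Sigma')=p|\chi(Y)|+2$. Since $\eps$ and $1/p$ can be made arbitrarily small, this proves the closed case.

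Now suppose that $\Sigma$ has punctures. There are at most $3|\chi(\Sigma)|$ of them. Given a large integer $k$, residual finiteness gives a finite cover $\widehat\Sigma$ of $\Sigma_0$ in which every puncture has degree at least $k$ over $\Sigma$. Every finite cover $\Sigma'$ of $\widehat\Sigma$ then has at most $3|\chi(\Sigma')|/k$ punctures. A virtual lift to $\widehat\Sigma$ has at least $k$ prongs at each puncture, so it extends to a pseudo-Anosov map of the closed surface obtained by filling them in. Apply the closed case to this map, and remove the preimages of the punctures. The characteristic polynomial of the closed cover divides that of the punctured cover. The ratio of their degrees tends to $1$ as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:criterion}]
Necessity follows from Theorem \ref{t:main}. Conversely, let $\lambda$ be a root of a factor as in the statement. Since $b_1(\Sigma')\geq3$, the factor has degree greater than two. Strong irreducibility shows that every positive power of $\lambda$ has the same degree over $\bQ$ as $\lambda$. In particular $\lambda$ is not a root of unity, and $\psi$ has infinite order.

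Suppose that a power of $\psi$ fixes an essential nonperipheral simple closed curve $c$. No component of $\Sigma\setminus c$ carries all of $H_1(\Sigma,\bZ/2\bZ)$. So each has at least two homeomorphic preimages in the mod $2$ homology cover. Hence every component $R$ of the preimage of $\Sigma\setminus c$ in $\Sigma'$ satisfies $|\chi(R)|\leq|\chi(\Sigma')|/2$.

A power of $\psi'$ preserves each $R$ and acts trivially on the dual graph of the decomposition. So a power of $\lambda$ is an eigenvalue on some $H_1(R,\bC)$. Its degree is then at most
\[
b_1(R)=1+|\chi(R)|\leq\tfrac12\big(b_1(\Sigma')+1\big)\leq\tfrac23b_1(\Sigma'),
\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:proportion}]
Put $e=\chi(\Sigma_{pA})/\chi(\Sigma)$. We pass to powers freely, so that the maps considered preserve their canonical pieces. The eigenvalues off the unit circle are then exactly those on the closed surfaces obtained by capping off the pseudo-Anosov pieces. This is because a power acts trivially on boundary classes, on the periodic pieces, and on the dual graph.

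Fix $k>3$. Let $\widehat\Sigma$ be a finite cover in which $\Sigma$, each canonical reducing curve and each puncture are covered with degree at least $k$ by every component of their preimages. Every finite cover of $\Sigma$ is covered by such a $\widehat\Sigma$.

In a finite cover $\Sigma'$ of $\widehat\Sigma$, each pseudo-Anosov piece $R$ has $|\chi(R)|\geq k$, and contributes at most $|\chi(R)|+2$ eigenvalues off the circle. So $u(\psi,\Sigma')\leq(1+2/k)e$. This gives the upper bound.

For the lower bound, let $R$ be a pseudo-Anosov piece of $\widehat\Sigma$. As in the proof of Theorem \ref{t:main}, capping it off gives a pseudo-Anosov map of a closed surface $\overline R$ with $|\chi(\overline R)|\geq(1-3/k)|\chi(R)|$. Apply Theorem \ref{t:main} to $\overline R$. The resulting cover restricts to a cover of $R$ which is trivial over each boundary curve.

Let $n$ be a common multiple of the degrees of these covers. Over each pseudo-Anosov piece take enough copies of its cover to reach degree $n$, and over every other piece take $n$ trivial copies. These glue together to a possibly disconnected cover of $\widehat\Sigma$. At least one component $\Sigma'$ has no fewer than $(1-\eps)(1-3/k)\,e\,|\chi(\Sigma')|$ eigenvalues off the unit circle. Since $b_1(\Sigma')\leq(1+2/k)|\chi(\Sigma')|$, letting $\eps\to0$ and $k\to\infty$ finishes the proof.
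\end{proof}

\section{Remarks and questions}\label{s:questions}
The cover in Theorem \ref{t:main} cannot be required to be regular. If a strongly irreducible factor has degree greater than $b_1(\Sigma')/2$, then the $k$th powers of its roots are simple eigenvalues of $(\psi')^k$, for every $k$. Some power of $\psi'$ commutes with the deck group. In a regular cover, the corresponding eigenlines therefore come from the maximal abelian subcover. If the deck group is nonabelian, this subcover has first Betti number at most $b_1(\Sigma')/2+1$.

The subgroup separability used in Sections \ref{s:round} and \ref{s:invariant} gives no control on the primes dividing the degree of the cover. So the part of Koberda's question which concerns $p$-covers is not answered here.

\begin{quest}
Fix a prime $p$. Is there a criterion like Theorem \ref{t:criterion} which uses only covers whose monodromy group is a $p$-group?
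\end{quest}

Our argument bounds the proportion of eigenvalues on the unit circle, but not their number.

\begin{quest}
Does every pseudo-Anosov class of a closed surface have virtual lifts to covers of arbitrarily large degree with a bounded number of eigenvalues on the unit circle?
\end{quest}

\end{document}
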